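# Typical unimodal attractors admit homeomorphisms of every entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the possible entropies of self-homeomorphisms of a typical tent map attractor, that is, of the inverse limit of a tent map on its core. For almost every slope, every value in $[0,\infty]$ occurs. For the same slopes, a generic point lies on no arc, and distinct homeomorphisms are never isotopic. The proof also shows that these attractors are all homeomorphic, so the core Ingram conjecture is false.

## 1. The problem and the results

For $\sqrt2<s<2$ let $T_s(x)=1-s|x|$ and $I_s=[1-s,1]$. Put

$$X_s=\{(x_0,x_1,\dots): x_n\in I_s,\ T_s(x_{n+1})=x_n\},\qquad \pi_n(x)=x_n .$$

The continuum $X_s$ is called the *core*. It is an attractor of a plane homeomorphism [5], which acts on it as the shift $\sigma_s$, with topological entropy $\log s$. The full tent inverse limit $K_s$ consists of $X_s$ and a ray converging to it.

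**Problem.** Which numbers are entropies of homeomorphisms of $X_s$? Is every such homeomorphism isotopic to a power of the shift?

### Previous results

All earlier results on tent inverse limits point to rigidity.

- Bruin and Štimac proved that every homeomorphism of $K_s$ is isotopic to some $\sigma_s^R$ [12] and has entropy $|R|\log s$ [13]. They proposed this as a step towards entropy rigidity for Hénon attractors. These results rest on the solution of Ingram's conjecture by Barge, Bruin and Štimac [4], which uses the ray.
- For the attractor $X_s$ itself, Anušić, Bruin and Činč proved the isotopy statement when the critical point is non-recurrent [2, Theorem 3]. These slopes form a null set, since the critical orbit is dense for almost every slope [11]. To my knowledge, both questions were open for every slope with dense critical orbit.
- When the critical orbit is dense, Boyland, de Carvalho and Hall showed that a generic point of $X_s$ is an endpoint [8]. They left open which type of endpoint is generic; the question is repeated in [1, §1]. One of the types consists of the *solitary* points, whose path component is a single point. Their existence for a residual set of slopes is proved in [1].

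Outside this family, Boroński, Činč and Oprocha realized every entropy on the pseudo-arc [7], by a different method.

### New results

Call $s$ **rich** if for all $a,b\in I_s$ and $\varepsilon>0$ there are $n\ge1$ and $0<d<\varepsilon$ such that $T_s^n$ is monotone on $[0,d]$ and

$$|T_s^n(0)-a|<\varepsilon,\qquad |T_s^n(d)-b|<\varepsilon .$$

**Theorem A.** *Let $s$ be rich.*

1. *For every $r\in[0,\infty]$, some homeomorphism of $X_s$ has topological entropy $r$.*
2. *The solitary points are residual in $X_s$.*
3. *Homotopic homeomorphisms of $X_s$ are equal. Hence the mapping class group of $X_s$ is the whole group $\mathrm{Homeo}(X_s)$, and it has cardinality $2^{\aleph_0}$.*

**Theorem B.** *If $s$ and $t$ are rich, then $X_s$ and $X_t$ are homeomorphic.*

**Theorem C.** *The rich slopes contain a dense $G_\delta$ subset of $(\sqrt2,2)$ of full Lebesgue measure.*

Theorems A and C settle the Problem, and the question from [8], for almost every slope. We make no claim about non-rich slopes or about Hénon and Lozi attractors.

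Theorem B comes from the characterization of $X_s$ that we need for Theorem A. It disproves the core Ingram conjecture, which asserts that different slopes give non-homeomorphic cores. That assertion is known for finite critical orbits [16, 18], for non-recurrent critical points [2], and for Fibonacci-like maps [14]. None of those slopes is rich, because rich slopes have dense critical orbit.

Transporting the maps $\sigma_t^k$ to $X_s$ by Theorem B also gives *topologically mixing* homeomorphisms of $X_s$ of entropy $r$, for almost every $r>\frac12\log2$.

### Method

The key idea comes from Bruin and Štimac [14]. They reconstruct the folding pattern of an arc-component by successive reflections in the midpoints of symmetric arcs, and deduce rigidity. We show that such a reconstruction can start from a lap of full height, wherever that lap occurs (Lemma 2). The lap can then be prolonged without disturbing the later reflections (Lemma 3). For rich slopes, this lets iterates of $T_s$ factor approximately through any composition of unimodal maps, with the other factor again such a composition. That property determines $X_s$, and it leaves enough freedom to prescribe dynamics.

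We write $h(g)$ for topological entropy and use these standard facts (see [10, 19]).

- For $s>\sqrt2$, every subinterval of $I_s$ is mapped onto $I_s$ by an iterate of $T_s$.
- A tent map of slope $t\in(1,2]$ has entropy $\log t$.
- We have $h(g^k)=kh(g)$, and entropy is carried by the nonwandering set.
- If an interval has $k$ subintervals with disjoint interiors whose $g$-images each cover it, then $h(g)\ge\log k$.

## 2. Folding maps and symmetric arcs

Intervals are compact and nondegenerate unless stated otherwise. Maps are continuous, "monotone" means strictly monotone, and $\|\cdot\|$ is the supremum norm. Composition is written as juxtaposition. A *lap* is a maximal interval of monotonicity.

A **fold** is a map of an interval with one or two laps. A **folding map** is a finite composition of folds. Compositions of folding maps, and their restrictions to subintervals, are folding.

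A lap $L$ of $w:J\to\mathbb R$ is **full** if $w(L)=w(J)$. A map is **based** if it is folding and its leftmost lap is full.

**Lemma 1.** *Every folding map has a full lap.*

*Proof.* A fold has one, since the images of its laps are nested. Suppose $L$ is a full lap of $w:J\to\mathbb R$ and $M$ is a full lap of a fold $U$ defined on $w(J)$. Then $(w|_L)^{-1}(M)$ is a full lap of $Uw$. ∎

For $a<u<b$, a **reflection at $u$** is a fold $R:[a,b]\to[a,u]$ that is the identity on $[a,u]$ and decreasing on $[u,b]$. The identity $w=wR$ says that $[R(b),b]$ is a symmetric arc for $w$ with midpoint $u$.

**Lemma 2 (reconstruction by reflections).** *Let $w:[a,b]\to\mathbb R$ be based, with first lap $[a,u_0]$. There are $u_0<\dots<u_k=b$, with $k\ge0$, and reflections $R_i:[a,u_i]\to[a,u_{i-1}]$ such that*
$$w=(w|_{[a,u_0]})R_1\cdots R_k .$$

*Proof.* Assume $w$ is not monotone. It suffices to find one reflection $R$, at some $u$, with $w=wR$. Then $u$ is a turning point of $w$, so $w|_{[a,u]}$ is based and has fewer laps, and induction applies.

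Suppose there is no such reflection. Write $w=U_m\cdots U_1$ with folds $U_j$, and put $w_0=\mathrm{id}$ and $w_j=U_j\cdots U_1$. We claim that for each $j$:

$(*)$ the last lap $[a_j,b]$ of $w_j$ is full, and $w_j(x)\ne w_j(b)$ for all $x<b$.

This holds for $j=0$. It passes from $j$ to $j+1$ if $U_{j+1}$ is monotone on the image of $w_j$. Otherwise the turning point of $U_{j+1}$ is $w_j(u)$ for some $u\in(a_j,b)$. The intervals

$$A=w_{j+1}([a_j,u]),\qquad B=w_{j+1}([u,b])$$

are nested and share the endpoint $w_{j+1}(u)$.

If $B\subset A$, define a reflection at $u$ by $R=(w_{j+1}|_{[a_j,u]})^{-1}w_{j+1}$ on $[u,b]$. Then $w_{j+1}R=w_{j+1}$, so $wR=w$, contrary to assumption.

Hence $A\subsetneq B$. So $[u,b]$ is a full lap of $w_{j+1}$, and on the image of $w_j$ the map $U_{j+1}$ takes the value $w_{j+1}(b)$ only at $w_j(b)$. This proves $(*)$.

For $j=m$, $(*)$ says that $w$ takes the value $w(b)$ only at $b$. But it also takes this value on its full first lap, which does not contain $b$. This is a contradiction. ∎

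**Lemma 3 (splicing).** *Let $a'<a<b$ and $v:[a',b]\to\mathbb R$. Suppose $v|_{[a,b]}$ is based, with first lap $[a,u]$. Then $v$ is folding in each of these cases:*

*(a) $v|_{[a',u]}$ is folding;*

*(b) $v|_{[a',a]}$ is folding, and $v$ maps some interval $[a'',a]$ monotonically onto $v([a,b])$.*

*Proof.* (a) Apply Lemma 2 to $v|_{[a,b]}$ and extend each reflection by the identity on $[a',a]$. The extensions are folds, and $v=(v|_{[a',u]})R_1\cdots R_k$.

(b) Let $R:[a',u]\to[a',a]$ be the reflection equal to $(v|_{[a'',a]})^{-1}v$ on $[a,u]$. Then $v|_{[a',u]}=(v|_{[a',a]})R$, and (a) applies. ∎

The lemma also holds with left and right interchanged. By (b), a map with finitely many laps is folding if the image of each lap lies in the image of the preceding one.

Let $\mathcal F(J,I)$ be the set of folding maps of $J$ **onto** $I$, and let $\overline{\mathcal F}(J,I)$ be its uniform closure. Both classes consist of surjections and are closed under composition.

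**Lemma 4.** *Let $\psi\in\mathcal F(J,I)$ and let $e$ be an endpoint of $I$. There is $\theta\in\mathcal F([0,1],J)$ such that $\psi\theta$ is based and not monotone, and $\psi\theta(0)=e$.*

*Proof.* Take a full lap of $\psi$ with endpoints $p,q$, where $\psi(p)=e$. Let $\theta$ run from $p$ through $q$ to an endpoint of $J$, and then back to the other endpoint of $J$. ∎

## 3. A characterization of the typical core

Consider an inverse sequence of intervals and surjections $f_n:I_{n+1}\to I_n$. Write $f_{n,m}=f_n\cdots f_{m-1}$, with $f_{n,n}=\mathrm{id}$.

Call the sequence **absorbing** if for every $n$, every $\psi\in\mathcal F(J,I_n)$ and every $\varepsilon>0$, there are $m>n$ and $\varphi\in\mathcal F(I_m,J)$ with

$$\|\psi\varphi-f_{n,m}\|<\varepsilon .$$

It is enough to find such a $\varphi$ in $\overline{\mathcal F}(I_m,J)$.

This definition is modelled on projective Fraïssé theory [6, 15]. The next proof is the classical approximation argument of Brown and Mioduszewski [9, 17].

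**Proposition 5.** *Any two absorbing sequences have homeomorphic inverse limits.*

*Proof.* Let $J_0$ and $J_1$ be their initial intervals, and let $\psi_0:J_1\to J_0$ be a homeomorphism. Given $\psi_i\in\mathcal F(J_{i+1},J_i)$, apply absorption in the sequence containing $J_i$. This gives a later term $J_{i+2}$ of that sequence, with bonding composition $F_i:J_{i+2}\to J_i$, and a map $\psi_{i+1}\in\mathcal F(J_{i+2},J_{i+1})$. By uniform continuity we can arrange that

$$\|C\psi_i\psi_{i+1}-CF_i\|<2^{-i}\tag{1}$$

for each of the finitely many compositions $C:J_i\to J_j$, $j\le i$, of previously chosen maps $\psi_l,F_l$, including the identity.

Put $A_k=F_{2k}$ and $B_k=\psi_{2k}\psi_{2k+1}$. For $x\in\varprojlim(J_{2k},A_k)$ and $z\in\varprojlim(J_{2k},B_k)$ define

$$H(x)_j=\lim_{k\to\infty}B_{j,k}(x_k),\qquad H'(z)_j=\lim_{k\to\infty}A_{j,k}(z_k).$$

By (1), the terms with indices $k$ and $k+1$ differ by less than $4^{-k}$. So $H$ and $H'$ are continuous maps between the two inverse limits. Using (1) with $C=A_{j,k}B_{k,l}$ gives

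$$|A_{j,k}(H(x)_k)-x_j|\le\sum_{l\ge k}4^{-l}.$$

Hence $H'H=\mathrm{id}$, and symmetrically $HH'=\mathrm{id}$.

The limit of the first sequence is therefore homeomorphic to $\varprojlim(J_i,\psi_i)$. The same argument with odd indices applies to the second sequence. ∎

For the rest of this section, and in Sections 4 and 5, fix a rich slope $s$. Write $T=T_s$ and $I=I_s$. The next lemma is a version of the mechanism behind the self-similarity theorem of Barge, Brucks and Diamond [3].

**Lemma 6.** *Let $w:J\to I$ be folding, not necessarily onto, and let $\varepsilon>0$. There are $N\ge1$, $d\in(0,1)$ and a decreasing homeomorphism $\lambda:J\to[0,d]$ with $\|T^N\lambda-w\|<\varepsilon$.*

*Proof.* First let $V:J\to I$ be a fold with image $K$. If $V$ has two laps, let $e$ be its turning value. Otherwise let $e$ be its value at the right endpoint of $J$. In both cases $e$ is an endpoint of $K$.

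Apply richness to two interior points of $K$ close to its endpoints. We obtain $n$ and $d<s-1$ with $T^n$ monotone on $[0,d]$, and an affine map $A:K\to K$, as close to the identity as we wish, with

$$A(K)=T^n([0,d]),\qquad A(e)=T^n(0).$$

Put $\lambda=(T^n|_{[0,d]})^{-1}AV$. If $V$ is monotone, $\lambda$ is a decreasing homeomorphism onto $[0,d]$. If $V$ has two laps, change the sign of $\lambda$ on the first lap, which makes $\lambda$ a monotone map into $[-d,d]\subset I$. Since $T^n$ is even, $T^n\lambda=AV$ in both cases. Thus every fold into $I$ is a uniform limit of maps $T^n\lambda$ with $\lambda$ monotone.

This extends to folding maps by induction on the number of folds. Write $w=w'U$, where $U$ is a fold onto the domain of $w'$. Approximate $w'$ by $T^N\lambda'$, and then approximate the fold $\lambda'U$ sufficiently well by $T^n\lambda$.

Finally, apply the first step once more to the monotone map $\lambda$. This gives the stated form. ∎

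**Proposition 7.** *The constant sequence $(I,T)$ is absorbing.*

*Proof.* Let $\psi\in\mathcal F(J,I)$, with $J=[a,b]$. If $\varphi$ works for $\psi\theta$, then $\theta\varphi$ works for $\psi$. So by Lemma 4 we may assume that $\psi$ is based, with first lap $[a,u]$ and $u<b$. Put $\beta=(\psi|_{[a,u]})^{-1}$.

By Lemma 6 there are $N_j\ge1$ and decreasing homeomorphisms $\lambda_j:J\to[0,d_j]$ with $T^{N_j}\lambda_j\to\psi$ uniformly.

*Step 1: making one lap exactly full.* Let $[a_j,u_j]$ be a full lap of $T^{N_j}\lambda_j|_{[a,u]}$, and let $M_j\subset I$ be its image. Then $M_j\to I$. Since $\psi|_{[a,u]}$ is a homeomorphism onto $I$, we get $a_j\to a$ and $u_j\to u$.

For large $j$ define $\rho_j:I\to I$ as follows. Reflect each component of $I\setminus M_j$ into $M_j$ across the adjacent endpoint, and then map $M_j$ onto $I$ by an increasing affine map. The maps $\rho_j$ are folding and tend to the identity. So $F_j=\rho_jT^{N_j}$ is folding and

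$$\|F_j-T^{N_j}\|\to0 .$$

The map $F_j\lambda_j$ sends $[a_j,u_j]$ monotonically onto $I$, and $F_j\lambda_j\to\psi$. Put $p_j=\lambda_j(u_j)$ and $q_j=\lambda_j(a_j)$, so that $0<p_j<q_j<1$. For large $j$,

$$F_j(p_j)=\psi(u),\qquad F_j(q_j)=\psi(a),$$

and $F_j|_{[p_j,1]}$ is based with first lap $[p_j,q_j]$.

*Step 2: lifting.* Let $\alpha_j:[u_j,b]\to[u,b]$ be the increasing affine bijection. Define $\varphi_j:[0,1]\to J$ by

$$\varphi_j=\begin{cases}\alpha_j\lambda_j^{-1}&\text{on }[0,p_j],\\ \beta F_j&\text{on }[p_j,1].\end{cases}$$

Both formulas give $u$ at $p_j$. On $[0,q_j]$ the map $\varphi_j$ decreases from $b$ to $a$. Its restriction to $[p_j,1]$ is based with first lap $[p_j,q_j]$. By Lemma 3(a), $\varphi_j\in\mathcal F([0,1],J)$.

On $[p_j,1]$ we have $\psi\varphi_j=F_j$. On $[0,p_j]$ we have

$$\psi\varphi_j-T^{N_j}=(\psi\alpha_j-T^{N_j}\lambda_j)\lambda_j^{-1}.$$

Hence $\psi\varphi_j-T^{N_j}\to0$ uniformly on $[0,1]$. Since $T^{N_j}$ is even, the map $x\mapsto\varphi_j(|x|)$ is the required element of $\mathcal F(I,J)$ for large $j$. ∎

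Propositions 5 and 7 show that **the inverse limit of every absorbing sequence is homeomorphic to $X_s$**. This proves Theorem B.

**Corollary 8.** *Let $f\in\overline{\mathcal F}(J_1,J)$, $\psi\in\mathcal F(J_2,J)$ and $\varepsilon>0$. There are $\psi'\in\mathcal F(I,J_1)$ and $\theta\in\mathcal F(I,J_2)$ with $\|f\psi'-\psi\theta\|<\varepsilon$.*

*Proof.* By approximation and rescaling, assume that $f$ is folding and $J=I$. By Proposition 7, choose $\varphi_1,\varphi_2$ with $\|f\varphi_1-T^{N_1}\|<\varepsilon/2$ and $\|\psi\varphi_2-T^{N_2}\|<\varepsilon/2$. Take $\psi'=\varphi_1T^{N_2}$ and $\theta=\varphi_2T^{N_1}$. ∎

## 4. Prescribing the entropy

We will build an absorbing sequence whose intervals carry compatible maps, all of the same entropy.

Let $\mathcal G$ be the class of maps $g:[p,q]\to[p,q]$ for which there is $u\in(p,q)$ such that:

- **(G1)** $g$ maps $[p,u]$ increasingly onto $[p,q]$, and $g(x)>x$ on $(p,u]$;
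- **(G2)** $g$ is a uniform limit of folding self-maps of $[p,q]$ that agree with $g$ on $[p,u]$.

This class is invariant under increasing changes of coordinate, and its members belong to $\overline{\mathcal F}$.

**Lemma 9.** *For every $r\in(0,\infty]$, some $g\in\mathcal G$ has $h(g)=r$.*

*Proof.* If $r<\infty$, choose $k$ with $t=e^{r/k}\le2$. Take the $k$-th iterate of $x\mapsto\min\{tx,t(1-x)\}$ on $[0,t/2]$.

For $r=\infty$, put $g(x)=2x$ on $[0,\frac12]$ and $g(1)=1$. For $j\ge1$, define $g$ on $[1-2^{-j},1-2^{-j-1}]$ to equal $1$ at both ends and to have $2j$ laps, each with image $[1-2^{-j},1]$. Then $g$ is continuous, and $h(g)\ge\log 2j$ for all $j$.

By Lemma 3(b), $g$ is folding on every $[0,x]$ with $x<1$. Precomposing with homeomorphisms $[0,1]\to[0,x]$ that fix $[0,\frac12]$ pointwise and tend to the identity gives (G2). ∎

**Lemma 10 (extension without new entropy).** *Let $g\in\mathcal G$ act on $[0,1]$, and let $\psi\in\mathcal F(J,[0,1])$. There are a map $g'\in\mathcal G$ on an interval $I'$ and a map $\varphi\in\overline{\mathcal F}(I',J)$ such that $\chi=\psi\varphi$ satisfies*
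$$\chi g'=g\chi,\qquad h(g')=h(g).$$

*Proof.* By Lemma 4 we may assume that $J=[0,1]$, that $\psi$ is based, and that $\psi(0)=0$. Let $\beta$ and $\gamma$ be the inverses of $\psi$ and $g$ on their first laps. Both are increasing and fix $0$. By (G1), $\gamma^k\to0$ uniformly.

Put $\Lambda(x)=1-|2x-1|$ and $W=\psi\Lambda$. Then $W$ is based and onto $[0,1]$, with $W(0)=0$ and $W(1-x)=W(x)$.

Let $I'=[-\infty,1]$, a compact interval after a change of coordinate. Define $\varphi(-\infty)=0$ and

$$\varphi(x)=\begin{cases}\beta(x),&0\le x\le1,\\ \Lambda(x+1),&-1\le x\le0,\\ \beta\gamma^kW(x+k+1),&-k-1\le x\le-k,\quad k\ge1.\end{cases}$$

This map vanishes at the nonpositive integers, is continuous, and is onto $J$.

*The map $\varphi$ lies in $\overline{\mathcal F}$.* It is folding on $[-1,1]$ by Lemma 3(b). For $k\ge1$, the piece on $[-k-1,-k]$, read from right to left, is based and has image $[0,\beta\gamma^k(1)]$. The piece to its right begins with a lap increasing from $0$ whose image contains this interval. By the mirror image of Lemma 3(b) and induction, $\varphi$ is folding on every $[-k-1,1]$.

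Precompose $\varphi$ with increasing homeomorphisms $I'\to[-k-1,1]$ that fix $[-k,1]$ pointwise. The resulting maps lie in $\mathcal F(I',J)$ and converge uniformly to $\varphi$.

*Definition of $g'$.* The map $\chi=\psi\varphi$ is the identity on $[0,1]$, and

$$\chi(x)=\gamma^kW(x+k+1)\quad\text{on }[-k-1,-k],\quad k\ge0 .$$

Put

$$g'(x)=\begin{cases}x+1,&-\infty\le x\le-1,\\ g\chi(x),&-1\le x\le1.\end{cases}$$

Both formulas give $0$ at $-1$. For $x\le-1$, the identity $\chi g'=g\chi$ follows from $g\gamma^k=\gamma^{k-1}$. For $x\ge-1$, it holds because $g'(x)\in[0,1]$.

*The map $g'$ lies in $\mathcal G$.* Let $[0,u]$ be the first lap of $g$. The folding map $\chi|_{[-1,1]}$ begins with a lap increasing from $0$ to $1$. Let $u'\in(-1,0)$ be the point of this lap with $\chi(u')=u$. Then $g'$ maps $[-\infty,u']$ increasingly onto $I'$, and $g'(x)>x$ on $(-\infty,u']$. This is (G1).

Now replace $g$, in the formula for $g'$, by a folding approximation $\tilde g$ from (G2). The map $\tilde g\chi|_{[-1,1]}$ is based with first lap $[-1,u']$. By Lemma 3(a), the resulting approximation of $g'$ is folding. It agrees with $g'$ on $[-\infty,u']$, so (G2) holds.

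*Entropy.* The interval $[0,1]$ is invariant, and $g'=g$ there. For $-\infty<x<0$ we have $g'(x)\ge\min\{x+1,0\}$, so all these points are wandering. The remaining point $-\infty$ is fixed. Hence $h(g')=h(g)$. ∎

**Proof of Theorem A(1).** For $r=0$ take the identity. For $r>0$ choose $g_0\in\mathcal G$ with entropy $r$. We construct $g_m\in\mathcal G$ on $I_m$ and $f_m\in\overline{\mathcal F}(I_{m+1},I_m)$, changing coordinates so that every $I_m$ is $[0,1]$.

Fix a countable dense subset $\mathcal D$ of $\mathcal F([0,1],[0,1])$. List all triples $(n,\psi,k)$ with $n\ge0$, $\psi\in\mathcal D$ and $k\ge1$, in such a way that the triple at position $m\ge0$ has $n\le m$.

At step $m$ take that triple. Corollary 8 gives surjective folding maps $\psi',\theta$ with

$$\|f_{n,m}g_m\psi'-\psi\theta\|<1/k .$$

Apply Lemma 10 to $g_m$ and $\psi'$. We obtain $g_{m+1}$, $\varphi$ and $\chi_m=\psi'\varphi$ with

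$$\chi_mg_{m+1}=g_m\chi_m,\qquad h(g_{m+1})=r .$$

Set $f_m=g_m\chi_m$. Then $\|f_{n,m+1}-\psi\theta\varphi\|<1/k$, with $\theta\varphi\in\overline{\mathcal F}$.

Since $\mathcal D$ is dense, the sequence $(I_m,f_m)$ is absorbing. So $Y=\varprojlim(I_m,f_m)$ is homeomorphic to $X_s$.

We have $f_mg_{m+1}=g_mf_m$, so $G(x)_m=g_m(x_m)$ defines a continuous map $G:Y\to Y$. Its image is compact and projects onto every $I_m$, so $G$ is onto. It is injective because

$$x_m=g_m\chi_m(x_{m+1})=\chi_m\big(G(x)_{m+1}\big).$$

Thus $G$ is a homeomorphism.

Each $g_m$ is a factor of $G$, so $h(G)\ge r$. Every open cover of $Y$ is refined by the pullback of an open cover of some $I_m$, so $h(G)\le\sup_m h(g_m)=r$. ∎

## 5. Solitary points and isotopy

**Proof of Theorem A(2).** For $\delta>0$ and $m\ge1$, let $E(\delta,m)$ be the set of initial points of paths $\alpha:[0,1]\to X_s$ with these two properties:

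- the image of $\pi_0\alpha$ has diameter at least $3\delta$;
- there do not exist $m$ subintervals of $[0,1]$ with disjoint interiors whose $\pi_0\alpha$-images each have diameter at least $\delta$.

Since $T$ is finite-to-one, $\pi_0\alpha$ is constant only if $\alpha$ is constant. By uniform continuity, every non-solitary point lies in some $E(1/k,m)$. It therefore suffices to show that each $E(\delta,m)$ is nowhere dense. We may assume $3\delta\le|I|$.

Take a basic open set $\pi_n^{-1}(V)$, with $V\subset I$ open and nonempty. By enlarging a small subinterval of $V$ continuously, find an interval $K\subset I$ whose interior meets $V$ and for which $|T^n(K)|=2\delta$.

Let $w:[0,2m+1]\to K$ map each $[i,i+1]$ affinely onto $K$. It is folding by Lemma 3(b). Choose $z\in(m,m+1)$ with $w(z)\in V$. By Lemma 6, choose $T^N\lambda$ so close to $w$ that $T^N\lambda(z)\in V$ and

$$|T^{n+N}\lambda([0,2m+1])|<3\delta,\qquad |T^{n+N}\lambda([i,i+1])|>\delta\quad(0\le i\le2m).$$

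The set $O=\lambda((m,m+1))\cap T^{-N}(V)$ is open and nonempty, and $\pi_{n+N}^{-1}(O)\subset\pi_n^{-1}(V)$.

Suppose a path $\alpha$ starts in $\pi_{n+N}^{-1}(O)$ and the image of $\pi_0\alpha$ has diameter at least $3\delta$. Then $\pi_{n+N}\alpha$ leaves $\lambda([0,2m+1])$. To do so it crosses $m$ of the intervals $\lambda([i,i+1])$ in succession. On each crossing, the image of $\pi_0\alpha$ has diameter greater than $\delta$. Hence $\pi_{n+N}^{-1}(O)$ misses $E(\delta,m)$. ∎

**Proof of Theorem A(3).** Let $G_0,G_1$ be homotopic homeomorphisms. If $x$ is solitary, so is $G_0(x)$. The homotopy gives a path from $G_0(x)$ to $G_1(x)$, so $G_0(x)=G_1(x)$. Solitary points are dense, so $G_0=G_1$.

By part (1) there are at least $2^{\aleph_0}$ homeomorphisms, and a compact metric space has no more. ∎

## 6. Almost every slope is rich

The parameter estimates below follow the approach of Brucks and Misiurewicz [11]. We need more than density of the critical orbit, so we give full proofs.

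Put $c_n(t)=T_t^n(0)$. An **$n$-cell** is a component of $(\sqrt2,2)$ with the zeros of $c_1,\dots,c_{n-1}$ removed. By induction there are finitely many $n$-cells, and $c_n$ is a polynomial of degree $n-1$ on each.

**Lemma 11.** *There is $C\ge1$ such that for all $n\ge2$, every $n$-cell $\omega$ and all $t,t'\in\omega$,*
$$C^{-1}t^n\le|c_n'(t)|\le Ct^n,\qquad |\omega|\le C2^{-n/2},\qquad (t/t')^n\le C .$$

*Proof.* We have $c_{n+1}'=\pm(tc_n'+c_n)$ and $|c_n|\le1$. With $B=1/(t-1)$, this gives

$$|c_{n+1}'|-B\ge t(|c_n'|-B),\qquad |c_{n+1}'|+B\le t(|c_n'|+B).$$

The upper bound on $|c_n'|$ follows. For the lower bound, note that $|c_2'|=1$ and $|c_3'|=2t-1$.

If $t\ge8/5$, then $|c_3'|-B>1/2$.

If $t\le8/5$, then $c_3=1+t-t^2>0$ and $c_4=(t-1)^2(t+1)>0$. Hence

$$|c_4'|=3t^2-2t-1>2,\qquad |c_5'|=4t^3-3t^2-2t+1\ge6\sqrt2-5>B+1 .$$

In both cases the first recursive inequality gives the lower bound for all later $n$.

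Since $|c_n(\omega)|\le2$, we get $|\omega|=O(2^{-n/2})$. This in turn bounds $(t/t')^n$. ∎

All but countably many $s$ lie in an $n$-cell $\omega_n(s)$ for every $n$.

**Lemma 12.** *For almost every $s$, we have $|c_n(\omega_n(s))|\ge2/5$ for infinitely many $n$.*

*Proof.* Call an $n$-cell $\omega$ *short* if $|c_n(\omega)|<2/5$. For $n\ge2$, an $n$-cell either is an $(n+1)$-cell or is split in two at a zero $t$ of $c_n$. At such a zero, $c_{n+1}(t)=1$ and $c_{n+2}(t)=1-t<-2/5$. So a resulting piece that is short at times $n+1$ and $n+2$ is not split at either time.

Along a chain of short cells, splittings are therefore at least three steps apart. For fixed $N$, only $O(2^{n/3})$ of the $n$-cells come from chains that are short at all times from $N$ to $n$. Their total length is $O(2^{n/3-n/2})$, which tends to $0$. Taking the union over $N$ of the resulting null sets proves the lemma. ∎

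**Proof of Theorem C.** Fix rationals $a\ne b$ and a rational $\varepsilon\in(0,1)$. Let $P$ be the open set of $t\in(\sqrt2,2)$ with $a,b\in\operatorname{int}I_t$. Let $O$ be the set of $t\in(\sqrt2,2)$ for which there are $n\ge1$ and $0<d<\varepsilon$ with

$$0\notin T_t^i([0,d])\quad(1\le i<n),\qquad |T_t^n(0)-a|<\varepsilon,\qquad |T_t^n(d)-b|<\varepsilon .$$

The first condition makes $T_t^n$ monotone on $[0,d]$. The set $O$ is open.

It suffices to show that $P\setminus O$ is null. The intersection of the complements of these sets, over all $a,b,\varepsilon$, is then a $G_\delta$ set of full measure consisting of rich slopes.

Let $s\in P$ satisfy Lemma 12. We show that $O$ fills a fixed positive proportion of infinitely many of the cells $\omega_n(s)$. Then $s$ is not a density point of $P\setminus O$, and Lebesgue's density theorem finishes the proof.

*Step 1: a long branch at the critical point.* Suppose $\omega=\omega_n(s)$ satisfies $|c_n(\omega)|\ge2/5$, and let $\omega^*$ be its middle third. By Lemma 11, $t^n|\omega|$ is bounded below for $t\in\omega$.

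For $2\le i<n$, the function $c_i$ is monotone and has no zero on $\omega$. So for $t\in\omega^*$,

$$|c_i(t)|\ge\tfrac13|\omega|\inf_\omega|c_i'|\ge\frac{t^i|\omega|}{3C^2}.$$

Also $c_1=1$. Hence there is $\kappa>0$, independent of $n$, such that

$$|c_n(\omega^*)|\ge\kappa,\qquad t^{n-i}|c_i(t)|>\kappa\quad(t\in\omega^*,\ 1\le i<n).$$

For $t\in\omega^*$, the interval $T_t^i([0,\kappa t^{-n}])$ therefore misses $0$ for $1\le i<n$. It follows that

$$T_t^n(x)=c_n(t)+\nu t^nx\qquad(0\le x\le\kappa t^{-n}),\tag{2}$$

where the sign $\nu=\pm1$ depends only on $\omega$.

Pass to a subsequence of these $n$ along which $\nu$ is constant and all the sets $c_n(\omega^*)$ contain one interval $Z$ with $|Z|<\kappa$. Since the cells shrink to $s$, we have $Z\subset I_s$.

*Step 2: steering the branch.* Some iterate of $T_s$ maps $Z$ onto $I_s$. By Lemma 1, some $T_s^k$ maps a subinterval of $Z$ monotonically onto $I_s$. Either orientation can be arranged, by following with the decreasing full lap $[0,1]$ of $T_s$ if necessary.

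So there are interior points $y,z$ of this subinterval such that

$$T_s^k(y)=a,\qquad T_s^k(z)=b,\qquad \operatorname{sign}(z-y)=\nu .$$

The segment between $y$ and $z$ lies in the interior of a lap of $T_s^k$. Hence its images under $T_s^i$, $0\le i<k$, miss $0$.

By continuity there is $\eta>0$, with $[y-\eta,y+\eta]\subset Z$, having the following property. Whenever $|t-s|<\eta$, $|y'-y|<\eta$ and $z'=y'+z-y$, the images of the segment between $y'$ and $z'$ under $T_t^i$, $0\le i<k$, miss $0$, and

$$|T_t^k(y')-a|<\varepsilon,\qquad |T_t^k(z')-b|<\varepsilon .$$

Let $n$ be large in the subsequence. By (2), every $t\in\omega^*$ with $|c_n(t)-y|<\eta$ belongs to $O$: use the iterate $n+k$ and $d=|z-y|t^{-n}$.

The $c_n$-image of this set of parameters has length $2\eta$, while $|c_n(\omega)|\le2$. By Lemma 11, these parameters fill a proportion at least $\eta/C^3$ of $\omega$. ∎
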